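\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainone}{Theorem~\ref{thm:main1}}
\newtheorem*{mainthree}{Theorem~\ref{thm:main3}}
\newcommand\abs[1]{\lvert #1\rvert}
\newcommand\rank{\operatorname{rank}}
\newcommand\cC{\mathcal C}
\newcommand\cT{\mathcal T}
\newcommand\cP{\mathcal P}
\newcommand\step[1]{\medskip\noindent\emph{#1}}

\begin{document}
\title{A separator theorem for pivot-minors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an $n$-vertex graph has linear rank-width $O(\sqrt n)$ if it excludes a fixed circle graph and the $1$-subdivision of a fixed complete graph as pivot-minors. The exponent is best possible, and both exclusions are necessary: every other class closed under pivot-minors has members of rank-width $\Omega(n)$. This extends the separator theorem of Alon, Seymour, and Thomas to dense graphs.

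The same two exclusions characterize the classes closed under pivot-minors that have rank $k$-brittleness $O(n/\sqrt k)$, linear neighborhood complexity, or only exponentially many $n$-vertex graphs.
\end{abstract}

\section{Introduction}

Graphs are finite and simple unless we say otherwise, and matrices are over the binary field. We write $A_G$ for the adjacency matrix of a graph $G$. The \emph{cut-rank} $\rho_G(X)$ of a set $X\subseteq V(G)$ is the rank of $A_G[X,V(G)\setminus X]$.

Kwon and Oum~\cite{KO} studied graphs that fall apart into small pieces along cuts of small rank. The \emph{rank $k$-brittleness} $\beta_k^\rho(G)$ is the least $\ell$ for which $V(G)$ has a partition into parts of size at most $k$ such that every union of parts has cut-rank at most $\ell$. They determined when this parameter is bounded on a class closed under vertex-minors.

A weaker way of falling apart is central to the theory of graph minors. Alon, Seymour, and Thomas~\cite{AST} showed that $n$-vertex graphs with no $K_t$ minor have balanced separators of size $O(\sqrt n)$. Consequently, deleting $O(n/\sqrt k)$ vertices leaves components of size at most $k$. We determine when the corresponding statements hold for cut-rank.

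The appropriate containment relation is that of \emph{pivot-minors}, defined in Section~\ref{sec:prelim}. It is more restrictive than the vertex-minor relation, and on bipartite graphs it describes minors of binary matroids, and hence minors of graphs~\cite{Oum}. A \emph{pivot-minor ideal} is a class of graphs closed under isomorphism and pivot-minors. A \emph{circle graph} is the intersection graph of chords of a circle. We write $J^{(1)}$ for the graph obtained from a graph $J$ by subdividing each edge once. Our first theorem is the separator theorem.

\begin{theorem}\label{thm:main1}
For every circle graph $H$ and positive integer $t$, there is a constant $a$ such that every $n$-vertex graph with no pivot-minor isomorphic to $H$ or $K_t^{(1)}$ has linear rank-width at most $a\sqrt n$.
\end{theorem}

In particular, such a graph has a bisection of cut-rank at most $a\sqrt n$. Our second theorem shows that the two exclusions mark an exact boundary, for rank-width and for several other properties. A graph $G$ has \emph{complexity at most $c$} if, for every nonempty $W\subseteq V(G)$, the matrix $A_G[V(G),W]$ has at most $c\abs W$ distinct rows. A class has \emph{linear neighborhood complexity} if one $c$ works for all its members. A class is \emph{monadically dependent} if no first-order transduction produces all graphs from it. We use this last notion only through three combinatorial theorems stated below.

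\begin{theorem}\label{thm:main2}
The following are equivalent for a pivot-minor ideal $\cC$.
\begin{enumerate}[(1)]
\item $\cC$ omits some circle graph and some $K_t^{(1)}$.
\item The $n$-vertex graphs in $\cC$ have linear rank-width $O(\sqrt n)$.
\item The $n$-vertex graphs in $\cC$ have rank-width $o(n)$.
\item There is $a$ such that $\beta_k^\rho(G)\le a\abs{V(G)}/\sqrt k$ for all $G\in\cC$ and all $k\ge1$.
\item $\cC$ has linear neighborhood complexity.
\item $\cC$ has at most $2^{O(n)}$ non-isomorphic $n$-vertex graphs.
\item $\cC$ is monadically dependent.
\end{enumerate}
If these fail, then $\cC$ has arbitrarily large graphs $G$ of rank-width $\Omega(\abs{V(G)})$.
\end{theorem}

For classes closed under vertex-minors, the width parameters are well understood. Rank-width is bounded exactly when a circle graph is omitted, by Geelen, Kwon, McCarty, and Wollan~\cite{GKMW}. Linear rank-width is bounded exactly when a forest is omitted, by a recent theorem of Choi and Oum~\cite{CO} extending the case of star forests in~\cite{KO}. Thus growth of order $\sqrt n$ never occurs for these classes. It does occur for pivot-minor ideals, for example for the fundamental graphs of planar graphs.

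Much less is known about pivot-minor ideals; see Campbell, Davies, and Hickingbotham~\cite{CDH}. To our knowledge, no sublinear bound was known under the hypothesis of Theorem~\ref{thm:main1}. The closest separator theorem, due to Korhonen and Lokshtanov~\cite{KL}, gives separators of size $O(\sqrt m)$ in $m$-edge graphs excluding an induced minor, and so gives no information on dense graphs.

Davies, Hatzel, Knauer, McCarty, and Ueckerdt~\cite{DHKMU} proved that a cosimple matroid of large girth, representable over a fixed finite field, has $M(K_t)$ or its dual as a minor. As an application, we obtain a counterpart for graphs that need not be bipartite.

\begin{theorem}\label{thm:main3}
For every circle graph $H$ and positive integer $t$, there is an integer $q$ such that every graph on at least two vertices has a pivot-minor isomorphic to $H$ or $K_t^{(1)}$, or has two vertices whose neighborhoods differ in at most $q$ vertices.
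\end{theorem}

Our proof uses no grid theorem or structure theorem. It relies on the results on monadic dependence of Dreier, M\"ahlmann, and Toru\'nczyk~\cite{DMT} and of Dreier, M\"ahlmann, McCarty, Pilipczuk, and Toru\'nczyk~\cite{DMMPT}. The main difficulty is that a single pivot can change most of a dense graph. We therefore keep track of the \emph{difference} between two neighborhoods, which survives all pivots performed away from it. In a graph of large rank-width, we first construct many sets of vertices, called bundles, whose differences are highly connected to the rest of the graph. If the rank-width is much larger than $\sqrt n$, then we can join the bundles one pair at a time, protecting each connection by forbidding pivots on only $O(\sqrt n)$ vertices. The resulting configuration contradicts monadic dependence.

Section~\ref{sec:prelim} collects definitions and tools. Section~\ref{sec:obs} shows that the two exclusions are necessary and that they imply monadic dependence. Section~\ref{sec:bundles} constructs bundles, and Section~\ref{sec:sep} proves Theorem~\ref{thm:main1}. Section~\ref{sec:comp} proves Theorem~\ref{thm:main2} and compares our result with the theorem for graph minors. Section~\ref{sec:appl} proves Theorem~\ref{thm:main3}.

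\section{Preliminaries}\label{sec:prelim}

Let $[n]=\{1,\ldots,n\}$. A vertex $w$ \emph{distinguishes} $u$ and $v$ if $A_G(u,w)\ne A_G(v,w)$; here $w$ may equal $u$ or $v$. Let $\Delta(u,v)$ be the set of vertices that distinguish $u$ and $v$. For a vertex set $C$, let $\Delta(C)=\bigcup_{u,v\in C}\Delta(u,v)$.

The \emph{rank-width} of $G$ is the least $k$ for which there is a subcubic tree with leaf set $V(G)$, each of whose edges displays a set of cut-rank at most $k$. The \emph{linear rank-width} is the least $k$ for which $V(G)$ has an ordering whose initial segments all have cut-rank at most $k$. It is at least the rank-width. The function $\rho_G$ is symmetric and submodular.

\paragraph{Pivot-minors}
Let $M$ be a symmetric $V\times V$ matrix and let $X\subseteq V$ be such that $M[X]$ is nonsingular. Listing $X$ first, we define the matrix obtained by \emph{pivoting} $X$ by
\[
M*X=\begin{pmatrix}P^{-1}&P^{-1}Q\\ Q^TP^{-1}&R+Q^TP^{-1}Q\end{pmatrix},
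\qquad\text{where}\quad M=\begin{pmatrix}P&Q\\Q^T&R\end{pmatrix}.
\]
The space $L(M*X)$ is obtained from $L(M)=\{(x,Mx)\}$ by exchanging the two coordinates at each element of $X$. In particular, a sequence of pivots is a single pivot. To \emph{eliminate} $X$ is to pivot $X$ and then delete it.

For a graph $G$, the matrix $A_G*X$ is the adjacency matrix of a graph $G\wedge X$, which can also be obtained by pivoting a sequence of edges within $X$. Such a graph is \emph{pivot-equivalent} to $G$ and has the same cut-rank function. Its induced subgraphs are the \emph{pivot-minors} of $G$. See~\cite{Oum,CO} for these facts.

\begin{lemma}\label{lem:freeze}
Let $u,u'\in F\subseteq V(G)$. Pivoting outside $F$ does not change whether $\Delta(u,u')\subseteq F$. If this inclusion holds, then it does not change $\Delta(u,u')$.
\end{lemma}
\begin{proof}
If two rows outside $X$ agree on $X$, then the formula for $M*X$ shows that their sum is unchanged. This gives the second assertion. The first follows because pivoting $X$ is an involution.
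\end{proof}

\begin{lemma}\label{lem:perturb}
Let $M$ be symmetric with $\rank(A_G+M)\le d$, and let $M[X]$ be nonsingular. Then there is $Y\subseteq X$ such that $G\wedge Y$ is defined and $\rank(A_{G\wedge Y}+M*X)\le2d$.
\end{lemma}
\begin{proof}
The symmetric matrix $A_G[X]$ has nullity at most $d$. So it has a nonsingular principal submatrix $A_G[Y]$ with $\abs{X\setminus Y}\le d$. The space $L(A_G)\cap L(M)$ has dimension at least $\abs V-d$. Its vectors whose two coordinates agree at each element of $X\setminus Y$ form a space of dimension at least $\abs V-2d$. Exchanging coordinates on $X$ maps this space into $L(A_G*Y)\cap L(M*X)$.
\end{proof}

\begin{lemma}[Oum~{\cite[Lemma 4.4]{Oum}}]\label{lem:oum}
Let $vw$ be an edge of $G$, and let $(X_1,X_2)$ and $(Y_1,Y_2)$ be partitions of $V(G)\setminus\{v\}$. Then
\[
\rho_{G-v}(X_1)+\rho_{(G\wedge vw)-v}(Y_1)\ge\rho_G(X_1\cap Y_1)+\rho_G(X_2\cap Y_2)-1.
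\]
\end{lemma}

\paragraph{Tangles}
A \emph{tangle of order $\theta\ge2$} in a graph $G$ on $V$ is a family $\cT$ of sets of cut-rank less than $\theta$ with the following properties. If $\rho_G(X)<\theta$, then $X$ or $V\setminus X$ is in $\cT$; no three members cover $V$; and no member has size $\abs V-1$. A graph of rank-width at least $\theta$ has a tangle of order $\theta$~\cite{RS,GGRW}. By the axioms, every singleton is in $\cT$, and so is every set of cut-rank less than $\theta$ contained in the union of two members.

The \emph{rank} of $Z\subseteq V$ in $\cT$ is
\[
r(Z)=\min\bigl(\{\rho_G(X):Z\subseteq X\in\cT\}\cup\{\theta\}\bigr).
\]
Submodularity of $\rho_G$ and the preceding remark show that $r$ is the rank function of a matroid, with $r(V)=\theta$. Tangles and their ranks are unchanged by pivoting.

\begin{lemma}\label{lem:tangle}
Let $r$ be the rank function of a tangle $\cT$ of order $\theta$ in $G$.
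\begin{enumerate}[(1)]
\item $r(C\cup\Delta(C))\le r(\Delta(C))+1$ for every $C\subseteq V$.
\item If $(F,P,Q)$ is a partition of $V$, then $F\cup P$ or $F\cup Q$ has rank at most $r(F)+\rho_{G-F}(P)$.
\item If $\theta'\ge2$ and $r(F)+\theta'\le\theta/3$, then
\[
\cT_F=\{P\subseteq V\setminus F:\rho_{G-F}(P)<\theta',\ r(F\cup P)<\theta/3\}
\]
is a tangle of order $\theta'$ in $G-F$. Its members satisfy $r(F\cup P)\le r(F)+\rho_{G-F}(P)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) and (2), we may assume that the claimed bound is less than $\theta$.

(1) Let $X\in\cT$ attain $r(\Delta(C))$. The rows of $C$ agree outside $X$. So if we add the vertices of $C$ to $X$ one at a time, then the cut-rank never exceeds $\rho_G(X)+1$ and the set stays in $\cT$.

(2) Let $X\in\cT$ attain $r(F)$. Both $X\cup P$ and $X\cup Q$ have cut-rank at most the claimed bound. If neither is in $\cT$, then their complements and $X$ are three members covering $V$.

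(3) The first axiom follows from (2). The other two follow from subadditivity of $r$ and $r(V)=\theta$. The inequality follows from (2), since the complement of a member is not a member.
\end{proof}

\paragraph{Neighborhood complexity}
We need Haussler's packing lemma~\cite{Haussler} with polynomial dependence on the complexity. To exhibit this dependence, we recall Chazelle's proof; see~\cite[Section 5.3]{Matousek}.

\begin{lemma}\label{lem:packing}
Let $G$ have complexity at most $c$, and let $q=34c^2$. For every nonnegative weighting $\mu$ of $V(G)$ and every set $R$ of at least two vertices, there are distinct $u,v\in R$ with $\mu(\Delta(u,v))\le q\,\mu(V(G))/\abs R$.
\end{lemma}
\begin{proof}
We may assume that $\mu(V(G))=1$ and that the minimum $\delta$ of $\mu(\Delta(u,v))$ over distinct $u,v\in R$ is positive. The rows of $A_G$ have VC-dimension at most $2c$, because $2^d\le cd$ implies $d\le 2c$.

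Sample $s=\lceil16c/\delta\rceil$ columns independently according to $\mu$. The rows of $R$ give points of the $s$-cube, which we weight by multiplicity. Give an edge of the cube the smaller weight of its ends. Any $m$ of these points span at most $2cm$ edges~\cite{HLW}. By repeatedly deleting a point of degree at most $4c$, we see that the total edge weight is at most $4c\abs R$.

Any $s-1$ of the columns divide $R$ into at most $cs$ classes. The remaining column splits a class of size $b$ into parts of sizes $b_1,b_2$, and the expectation of $\min(b_1,b_2)\ge b_1b_2/b$ is at least $\delta(b-1)/2$. Summing over the $s$ directions gives $s\delta(\abs R-cs)/2\le4c\abs R$. Thus $\abs R\le2cs\le34c^2/\delta$.
\end{proof}

\paragraph{Monadic dependence}
A \emph{$k$-flip} of a graph is obtained by partitioning its vertices into at most $k$ parts and complementing the adjacency within some parts and between some pairs of parts.

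\begin{theorem}[Dreier, M\"ahlmann, and Toru\'nczyk~\cite{DMT}]\label{thm:break}
Let $\cC$ be monadically dependent. For every $d$ there is $k$ such that for every $m$ the following holds. If $G\in\cC$ and $W\subseteq V(G)$ is sufficiently large in terms of $\cC$, $d$, and $m$, then $W$ has two subsets of size $m$ at distance greater than $d$ in some $k$-flip of $G$.
\end{theorem}

\begin{theorem}[Dreier, M\"ahlmann, McCarty, Pilipczuk, and Toru\'nczyk~\cite{DMMPT}]\label{thm:almost}
Let $\cC$ be monadically dependent. For every $\varepsilon>0$ there is $c_\varepsilon$ such that $A_G[V(G),W]$ has at most $c_\varepsilon\abs W^{1+\varepsilon}$ distinct rows whenever $G\in\cC$ and $\emptyset\ne W\subseteq V(G)$.
\end{theorem}

\section{The two obstructions}\label{sec:obs}

We first show that neither exclusion can be dropped.

\begin{lemma}\label{lem:lower}
Suppose that $\cC$ contains all circle graphs or is a pivot-minor ideal containing all $K_t^{(1)}$. Then there are $\varepsilon>0$ and arbitrarily large graphs $G\in\cC$, say on $n$ vertices, such that $\rho_G(X)\ge\varepsilon n$ whenever $n/3\le\abs X\le2n/3$. Moreover, (2)--(7) of Theorem~\ref{thm:main2} all fail.
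\end{lemma}
\begin{proof}
For every graph $J$, the class $\cC$ contains a graph $G_J$ obtained from $J^{(1)}$ by adding some edges, possibly none, between subdividing vertices. This is clear if $\cC$ contains all $K_t^{(1)}$. For circle graphs, assign disjoint arcs to the vertices of $J$. Represent each vertex by the chord joining the ends of its arc, and each edge by a chord joining the interiors of the two corresponding arcs.

Let $J$ range over a family of cubic expanders. For each set $X$ as in the statement, $\Omega(n)$ edges of $J^{(1)}$ leave $X$. After complementing $X$ if necessary, at least half of them have their end in $V(J)$ inside $X$. The submatrix with rows $X\cap V(J)$ and columns $V(G_J)\setminus X$ then has $\Omega(n)$ ones, at most three in each row and two in each column. So its rank is $\Omega(n)$. This refutes (2) and (3), and also (4) with $k=\lfloor n/3\rfloor$.

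In $G_{K_m}$, there are $\binom m2$ distinct rows on $m$ columns. This refutes (5), and also (7) by Theorem~\ref{thm:almost}. Finally, $J$ is determined by $G_J$ and a subset of its vertices, and there are $2^{\Omega(m\log m)}$ non-isomorphic cubic graphs for each large even order $m$. This refutes (6).
\end{proof}

For the converse, we use the induced subgraphs that witness the failure of monadic dependence. We regard a symmetric matrix as a graph with loops at its nonzero diagonal entries.

For $\ell\ge1$, an \emph{$\ell$-crossing of order $n$} consists of \emph{roots} $a_1,\ldots,a_n,b_1,\ldots,b_n$ and disjoint $\ell$-vertex paths $P_{ij}$ for $i,j\in[n]$. We say that $P_{ij}$ is in row $i$ and column $j$. The left side has one of three types.
\begin{itemize}
\item \emph{Star}: $a_i$ is adjacent to the first vertices of the paths in row $i$.
\item \emph{Clique}: in addition, the first vertices in each row are pairwise adjacent.
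\item \emph{Half-graph}: $a_i$ is adjacent to the first vertices in all rows $i'\ge i$.
\end{itemize}
The right side also has one of these types, using the roots $b_j$, the last vertices, and the columns. There are no other edges between distinct vertices. The roots $a_i$ form \emph{layer} $0$, the $h$-th vertices of the paths form layer $h$, and the roots $b_j$ form layer $\ell+1$. Each layer is entirely looped or entirely unlooped. The \emph{shape} of a crossing consists of $\ell$, the two types, and the set of looped layers.

The \emph{comparability grid} of order $n$ is the comparability graph of the coordinatewise order on $[n]^2$.

\begin{theorem}[Dreier, M\"ahlmann, and Toru\'nczyk~\cite{DMT}]\label{thm:patterns}
If a class closed under induced subgraphs is not monadically dependent, then there is $\ell$ such that, for every $n$, it contains the comparability grid of order $n$ or a flip of a loopless $\ell$-crossing of order $n$ whose parts are the layers.
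\end{theorem}

\begin{lemma}\label{lem:circle}
Every circle graph is a pivot-minor of a comparability grid.
\end{lemma}
\begin{proof}
Divide the circle into two arcs, and call a chord bad if its ends are in the same arc. If there is no bad chord, then the graph is a permutation graph, and so an induced subgraph of a comparability grid. Otherwise, write the cyclic sequence of ends as $xBD$, where $x$ is bad and $B$ and $D$ meet at a point of the arc not containing $x$. With two new chords $u,v$, the diagram $uvBuxvD$ has fewer bad chords. Eliminating $\{u,v\}$ changes exactly the adjacencies between $x$ and the other chords with one end in $B$, and so restores the original graph. The result follows by induction.
\end{proof}

Fix a pivot-minor ideal $\cC$. Let $\cC_d$ be the set of symmetric matrices $M$ such that $\rank(A_G+M)\le d$ for some $G\in\cC$. By Lemma~\ref{lem:perturb}, any sequence of pivots and deletions takes a member of $\cC_d$ into $\cC_{2d}$. A shape \emph{occurs} if some $\cC_d$ contains the crossings of that shape of every order.

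We will use the following observation several times. Suppose that a path is attached to the rest of a looped graph only at its end $s$, and has a looped vertex other than $s$. Then we can \emph{toggle} the loop at $s$: shorten the path to end at the first such vertex, and eliminate its vertices other than $s$, starting from the far end.

\begin{lemma}\label{lem:stars}
If some shape occurs, then a shape with two star sides occurs.
\end{lemma}
\begin{proof}
We begin with two ways of changing the left side by means of extra vertices $s_1,\ldots,s_n$.

\step{(a) A clique side.}
Suppose that $s_i$ is looped and adjacent precisely to $a_i$ and the first vertices in row $i$. Delete all $a_i$ and pivot all $s_i$. The left side becomes a star side with roots $s_i$.

\step{(b) A half-graph side.}
Suppose that $s_j$ is adjacent precisely to the $a_i$ with $i\le j$. Let all $a_i$ have diagonal entry $\alpha$ and all $s_i$ have diagonal entry $\gamma$, where $\alpha\gamma=0$. Let $N$ be the upper triangular all-ones matrix and $K=N^{-1}$, which is bidiagonal. Then
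\[
\begin{pmatrix}\alpha I&N\\N^T&\gamma I\end{pmatrix}^{-1}
=\begin{pmatrix}\gamma K^TK&K^T\\K&\alpha KK^T\end{pmatrix}.
\]
A first vertex in row $i$ has column $Ne_i$ on the roots. Thus, after we pivot all $a_i$ and $s_i$, it is adjacent to $s_i$ and to no other $s_j$, and $\gamma$ is added to all entries among the first vertices of each row. Delete the $a_i$ and keep only the rows with $i$ odd and $i<n$. The $s_i$ are now roots of a star side if $\gamma=0$, and of a clique side if $\gamma=1$.

\step{If the right side is not a half-graph, then the left side can be made a star.}
Start with a larger crossing. Keep rows $0,\ldots,n$, where row $0$ is the first, and delete $a_0$. Besides $n$ main columns, reserve a column $j_i$ for each $i\in[n]$. In that column keep only $P_{ij_i}$ and $P_{0j_i}$, together with $b_{j_i}$ if the right side is a star. Delete the rest of row $0$. This gives a path from the first vertex $s_i$ of $P_{ij_i}$ to the first vertex $s_i'$ of $P_{0j_i}$.

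For a half-graph side, either $s_i$ is unlooped, or $s_i'$ is looped and we can toggle $s_i$. Then (b) applies with $\gamma=0$. For a clique side, (a) applies at once if layer $1$ is looped. Otherwise, add the all-ones matrix on the $s_i'$, which has rank one. They become looped and nonadjacent, so we can toggle each $s_i$ and apply (a). The type of the right side is unchanged throughout.

\step{If both sides are half-graphs, then one can be changed.}
Reserve the first column and delete its root. Let $s_i$ be the first vertex of its path in row $i$. If layer $0$ or $1$ is unlooped, then (b) applies. By symmetry, we may assume that layers $0,1,\ell,\ell+1$ are looped. If $\ell\ge2$, then we toggle each $s_i$ along its path and apply (b).

Suppose that $\ell=1$. Take a crossing of order $6n$ with middle vertices $x_{i,j}$, and eliminate all roots. The resulting matrix is the identity plus the matrix whose entry at $x_{i,j},x_{i',j'}$ is $\min(i,i')+\min(j,j')$ modulo $2$. For $i,j\in[n]$, put
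\[
a_i'=x_{4i,4i},\qquad z_i=x_{4i+1,4i-1},\qquad x'_{i,j}=x_{4i+1,4n+2j},\qquad b_j'=x_{1,4n+2j-1}.
\]
Up to a matrix constant on each pair of these four families, the vertices $a_i',x_{i,j}',b_j'$ induce a looped $1$-crossing with two half-graph sides, and $z_i$ is a looped vertex adjacent only to $a_i'$. That matrix has rank at most $4$. Eliminating the $z_i$ makes layer $0$ unlooped, a case already treated.

Hence we may assume that one side is not a half-graph. We then make the other side a star, and repeat with the sides exchanged.
\end{proof}

\begin{proposition}\label{prop:dependent}
A pivot-minor ideal $\cC$ omitting a circle graph and some $K_t^{(1)}$ is monadically dependent.
\end{proposition}
\begin{proof}
Suppose not. A flip on the layers of an $\ell$-crossing adds a matrix of rank at most $\ell+2$, apart from diagonal entries constant on each layer. So some shape occurs, by Theorem~\ref{thm:patterns} and Lemma~\ref{lem:circle}. By Lemma~\ref{lem:stars}, we may assume that both sides are stars.

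A large crossing of this shape has an induced subdivision of $K_m$ whose branch vertices are left roots, and in which each subdivided edge $v_0v_1\cdots v_h$ goes to a right root and back to a left root exactly six times. The sequence $d_1,\ldots,d_h$ of diagonal entries is a word repeated six times. Write $D_{i,j}$ for the determinant on $v_i,\ldots,v_j$. Since $\mathrm{GL}_2(2)$ has order $6$,
\[
\begin{pmatrix}D_{1,h}&D_{1,h-1}\\D_{2,h}&D_{2,h-1}\end{pmatrix}
=\prod_{i=1}^h\begin{pmatrix}d_i&1\\1&0\end{pmatrix}=I.
\]
So we can eliminate $v_2,\ldots,v_{h-1}$, leaving $v_1$ unlooped and adjacent to $v_0$ and $v_h$. We obtain $K_m^{(1)}$ with loops at some branch vertices. Pair up these vertices, and in each pair use one to toggle the other. Thus some $\cC_d$ contains every $K_m^{(1)}$.

Let $G\in\cC$ be such that $E=A_G+A_{K_m^{(1)}}$ has rank at most $d$. This matrix has zero diagonal and at most $2^d$ distinct rows. For large $m$, Ramsey's theorem gives a copy of $K_{t+3}^{(1)}$ in which all branch vertices have the same row of $E$, and so do all subdividing vertices. On this copy, $G$ is either $K_{t+3}^{(1)}$ or its bipartite complement. In the latter case, pivot an edge joining a branch vertex $v$ to the subdividing vertex of an edge $xy$ with $v\notin\{x,y\}$. The other $t$ branch vertices then give an induced $K_t^{(1)}$. In either case we have a contradiction.
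\end{proof}

\section{Bundles}\label{sec:bundles}

Here we construct the sets that will later be joined to one another. Their role is similar to that of the trees in a mesh of Diestel, Jensen, Gorbunov, and Thomassen~\cite{DJGT}. It is essential that all bounds below are linear in $\kappa$.

\begin{proposition}\label{prop:bundle}
For every positive integer $s$, there is an integer $g\ge2$ with the following property. Let $c,\kappa$ be positive integers and $D=gc^9\kappa$. Suppose that every graph pivot-equivalent to $G$ has complexity at most $c$. Let $U\subseteq F\subseteq V(G)$ with $\abs U\le s$, and let $r$ be the rank function of a tangle $\cT$ of order $\theta\ge3D$ in $G-F$. Then, after pivoting outside $F$, there is $C\subseteq V(G)\setminus F$ such that
\[
\kappa\le r(\Delta(C)\setminus F)\le D
\]
and at least one of the following holds.
\begin{enumerate}[(i)]
\item $\abs C=2$.
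\item For each $u\in U$, some vertex outside $F\cup C\cup\Delta(C)$ distinguishes $u$ from the vertices of $C$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that the conclusion fails. We take $g$ sufficiently large in terms of $s$. Let $V_0=V(G)\setminus F$ and $q=34c^2$. In this proof all sets $\Delta(\cdot)$ are intersected with $V_0$, and we write $Z(C)=C\cup\Delta(C)$.

Call $C\subseteq V_0$ a \emph{bundle} if $\kappa\le r(\Delta(C))\le D$. Two bundles $C,C'$ are \emph{separated} if some vertex of $V_0\setminus(Z(C)\cup Z(C'))$ distinguishes the vertices of $C$ from those of $C'$. As (ii) fails, each bundle $C$ has a vertex $u_C\in U$ with $\Delta(u_C,x)\subseteq Z(C)$ for all $x\in C$. Separated bundles have different such vertices. Therefore:
\begin{equation}\label{eq:sep}
\text{no graph obtained by pivoting outside $F$ has $s+1$ pairwise separated bundles.}
\end{equation}
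In Steps 1--3 we show that, after adding a matrix of bounded rank and discarding a set of small rank, all neighborhoods have small rank. In Steps 4 and 5 we pivot a long induced path to contradict~\eqref{eq:sep}.

\step{Step 1. Clusters.}
As (i) fails, $r(\Delta(u,v))$ is less than $\kappa$ or greater than $D$ for all $u,v\in V_0$. Hence $r(\Delta(u,v))<\kappa$ defines an equivalence relation on $V_0$. Call its classes \emph{clusters}. A cluster $O$ is \emph{big} if $r(\Delta(O))\ge\kappa$, and \emph{small} otherwise. By Lemma~\ref{lem:tangle}(1), a small cluster has $r(Z(O))\le\kappa$.

If a subset $O'$ of a cluster has $r(\Delta(O'))\ge\kappa$, then a minimal subset $C$ of $O'$ with this property is a bundle with $r(Z(C))\le2\kappa$. Such bundles in different clusters are separated, because $D\ge4\kappa$. So there are at most $s$ big clusters.

Let $E$ be the union of those sets $\Delta(u,u')$, with $u,u'\in U$, that have rank at most $5\kappa$. Then $r(E)\le5s^2\kappa$. We claim that for each $w\in V_0\setminus E$ and each big cluster $O$ there is $\pi_w(O)\in\{0,1\}$ with
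\begin{equation}\label{eq:profile}
r(\{v\in O:A_G(w,v)\ne\pi_w(O)\})\le2\kappa.
\end{equation}
Otherwise, both sets $O_i=\{v\in O\setminus\{w\}:A_G(w,v)=i\}$ have rank at least $\kappa+1$. By Lemma~\ref{lem:tangle}(1), each contains a bundle $C_i$ with $r(Z(C_i))\le2\kappa$. Since $w\notin Z(C_i)$, the vertex $w$ distinguishes $u_{C_0}$ and $u_{C_1}$. But for $x_i\in C_i$ we have
\[
\Delta(u_{C_0},u_{C_1})\subseteq Z(C_0)\cup\Delta(x_0,x_1)\cup Z(C_1),
\]
which has rank at most $5\kappa$. Thus $w\in E$, a contradiction. We call $\pi_w$ the \emph{profile} of $w$. There are at most $2^s$ profiles.

\step{Step 2. At most $2^s$ small clusters meet $V_0\setminus E$.}
Let $Y$ be the union of these clusters, and let $R$ consist of one representative outside $E$ from each. By~\eqref{eq:profile}, distinct $u,v\in R$ with the same profile satisfy
\begin{equation}\label{eq:far}
r(\Delta(u,v)\cap Y)>D-4s\kappa-5s^2\kappa\ge D/2.
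\end{equation}
For nonempty $R'\subseteq R$, partition $Y$ by neighborhoods in $R'$, and call the parts \emph{$R'$-atoms}. There are at most $c\abs{R'}$ of them. Let $p=6\cdot2^scq$. We may assume that $D\ge2^{s+2}cqp^2\kappa$.

We construct a random set $W$ with $\abs W\le\abs R$. Suppose that $R'\subseteq R$ has at least two vertices, all with the same profile. Apply Lemma~\ref{lem:packing} with weight $1$ on one vertex of each $R'$-atom. Some two vertices of $R'$ differ on at most $cq$ atoms, and by~\eqref{eq:far} one of these atoms has rank at least $D/(2cq)$. Put into $W$ a uniformly random element of a basis of this atom in the matroid $r$. For any fixed small cluster $O$, this element lies in $\Delta(O)$ with probability at most $2cq\kappa/D\le1/(2p^2)$. All elements of the atom split $R'$ into the same two nonempty parts, and we recurse on these parts. We start this procedure from each profile class of $R$.

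For two clusters whose representatives have the same profile, consider the element chosen when those representatives are split. With probability at least $1-1/p^2$, it distinguishes every vertex of one cluster from every vertex of the other.

Call an $R$-atom \emph{wide} if it meets at least $2^sp$ clusters, and let $m$ be the number of wide atoms. A wide atom has $p$ vertices in distinct clusters whose representatives have the same profile. With probability at least $1/2$, these vertices have distinct neighborhoods in $W$. So for some $W$ there are at least $mp/2$ distinct neighborhoods in $R\cup W$. It follows that $mp\le4c\abs R$.

Give one vertex of each wide atom weight $p$, and one vertex of every other $R$-atom weight $1$. The total weight is at most $5c\abs R$. If $\abs R>2^s$, then Lemma~\ref{lem:packing}, applied to a largest profile class, gives distinct $u,v$ in that class for which $\Delta(u,v)$ has weight at most $5\cdot2^scq<p$. Thus $\Delta(u,v)\cap Y$ is a union of fewer than $p$ atoms, none of them wide. Its rank is at most $2^sp^2\kappa\le D/2$, contrary to~\eqref{eq:far}.

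\step{Step 3. A perturbation with neighborhoods of small rank.}
Color each vertex outside $E$ that lies in a big cluster by its cluster and its profile. There are at most $d=s2^s$ colors. Let $K$ be the union of the color classes of rank at least $5\kappa$, and let $N_0=V_0\setminus K$. By Step 2,
\[
r(N_0)\le(5s^2+2^s+5d)\kappa.
\]
For $v,v'\in K$, let $B(v,v')=\pi_v(O')$, where $O'$ is the cluster of $v'$. Let all other entries of the $V(G)\times V(G)$ matrix $B$ be zero. On $K$, the entries depend only on the two colors, so $\rank B\le d$.

The matrix $B$ is symmetric. Indeed, choose sets of size and rank $5\kappa$ in the color classes of $v$ and $v'$. By~\eqref{eq:profile}, at least $3/5$ of the entries of $A_G$ between these sets equal $B(v,v')$, and at least $3/5$ equal $B(v',v)$.

Let $S=A_G+B$, and let $\Gamma$ be the graph on $K$ given by the off-diagonal entries of $S$. Write $N[\cdot]$ for closed neighborhoods in $\Gamma$. By~\eqref{eq:profile}, each $N[v]$ has rank at most $\lambda=(2s+1)\kappa$. Put
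\[
h=4^{d+1},\qquad L_0=h\kappa+(2^h+2)\lambda,\qquad L=(2hs+1)(L_0+\lambda).
\]
We may assume that $r(N_0)+L+2\lambda+d\le D$.

\step{Step 4. An induced path.}
Call a set \emph{large} if its complement in $V_0$ has rank less than $\theta$. Any two large sets meet. We claim that $\Gamma-N$ has a large component whenever $N\subseteq K$ and $r(N)\le L+2\lambda$. Let $X\in\cT$ attain $r(N_0\cup N)$. For each union $Q$ of components of $\Gamma-X$, we have $\rho_{G-F}(X\cup Q)\le\rho_{G-F}(X)+d<\theta$. If $X\cup Q\in\cT$ for every single component $Q$, then taking unions one at a time gives $V_0\in\cT$. So for some component $Q$, the complement of $X\cup Q$ is in $\cT$. This complement and $X$ each have rank at most $D$, so $Q$ is large. This proves the claim.

We now use the path argument of Gy\'arf\'as~\cite{Gyarfas}. Let $K_0$ be the large component of $\Gamma$, and choose $p_1\in K_0$. Given $p_1,\ldots,p_i$, let $K_i\subseteq K_{i-1}$ be the large component of $\Gamma-N[\{p_1,\ldots,p_i\}]$. The connected set $K_{i-1}$ meets $N[p_i]$, so it contains a neighbor $p_{i+1}$ of $p_i$ that has a neighbor in $K_i$. This constructs an induced path. Stop when its closed neighborhood first has rank at least $L+\lambda$.

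Two consecutive leading principal minors of $S$ on this path cannot both vanish, by their three-term recurrence. After dropping the last vertex if necessary, we have an induced path $P=p_1\cdots p_m$ with $S[P]$ nonsingular and $L\le r(N[P])\le L+2\lambda$.

\step{Step 5. Pivoting the path.}
Let $S'=S*P$. By Lemma~\ref{lem:perturb}, pivoting $G$ inside $P$ gives a graph $G'$ with $\rank(A_{G'}+S')\le2d$. From now on, $\Delta$ and $Z$ refer to $G'$.

Let $f_i$ and $g_i$ be the determinants of $S$ on $\{p_1,\ldots,p_{i-1}\}$ and $\{p_{i+1},\ldots,p_m\}$, with empty determinants equal to $1$. Cofactor expansion gives
\begin{equation}\label{eq:inverse}
S'(p_i,p_j)=f_ig_j\quad(i\le j),\qquad f_{i+1}g_i+f_ig_{i+1}=\det S[P]=1.
\end{equation}
So the vectors $(f_i,g_i)$ are nonzero, and consecutive ones differ. Color $p_i$ by $(f_i,g_i)$ together with its row of $A_{G'}+S'$. There are at most $h$ colors. For a monochromatic set $C$, we may compute $\Delta(C)$ from $S'$ instead of $A_{G'}$. In particular, $\Delta(C)\subseteq N[P]\cup N_0$ has rank at most $D$.

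We claim that every subpath $I$ with $r(N[I])>L_0$ contains a monochromatic bundle. Otherwise the union of $Z(C)$ over the color classes $C$ of $I$ has rank at most $h\kappa$. Consider a vertex $z\in N[I]$ outside this union and not adjacent in $\Gamma$ to an end of $I$. Then $z\notin P$. The column $S'[I,z]$ is constant on each color class, and so has at most $2^h$ possible values. Since $S[P,z]=S[P]\,S'[P,z]$ and $S[P]$ is tridiagonal, this column determines the neighbors of $z$ in the interior of $I$. Thus all such $z$ with a given column have a common neighbor in $\Gamma$, and form a set of rank at most $\lambda$. This gives $r(N[I])\le L_0$, proving the claim.

Greedily choose $2hs+1$ consecutive disjoint subpaths $I$ of $P$ with $L_0<r(N[I])\le L_0+\lambda$. Each has at least two vertices. Among the odd-numbered subpaths, some $s+1$ contain bundles of the same color. Let $(\phi,\psi)$ be the first component of this color. Between any two of these bundles there is a vertex $p_j$ with $(f_j,g_j)\ne(\phi,\psi)$. By~\eqref{eq:inverse}, its entries in $S'$ are all $\phi g_j$ on the earlier bundle and all $f_j\psi$ on the later one, and these values differ. Both bundles have the same row of $A_{G'}+S'$, so $p_j$ separates them in $G'$. This contradicts~\eqref{eq:sep}.
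\end{proof}

\section{Pivot-minor ideals of small rank-width}\label{sec:sep}

We now prove the separator theorem.

\begin{mainone}
For every circle graph $H$ and positive integer $t$, there is a constant $a$ such that every $n$-vertex graph with no pivot-minor isomorphic to $H$ or $K_t^{(1)}$ has linear rank-width at most $a\sqrt n$.
\end{mainone}

The next lemma joins two highly connected sets by a connection that can be protected with $2\sqrt n$ vertices. It is the source of the square root.

\begin{lemma}\label{lem:link}
Suppose that $G$ has $n$ vertices and every graph pivot-equivalent to $G$ has complexity at most $c$. Let $q=34c^2$. Let $T,T',R$ be disjoint vertex sets such that
\[
\rank A_G[T\cup P,T'\cup Q]>2q\sqrt n
\]
for every partition $(P,Q)$ of $R$. Then, after pivoting inside $R$, there are $a,a'\in T$ with $\abs{\Delta(a,a')}\le\sqrt n$ and a vertex $v\in\Delta(a,a')$ such that either
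\begin{enumerate}[(i)]
\item $v\in T'$, or
\item $v\in R\cap\Delta(b,b')$ for some $b,b'\in T'$ with $\abs{\Delta(b,b')}\le\sqrt n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $R$ contains an edge $vw$. By Lemma~\ref{lem:oum}, applied to $G[T\cup T'\cup R]$, the hypothesis holds for $R\setminus\{v\}$ in $G$ or in $G\wedge vw$. By induction, we may assume that $R$ contains no edge.

Choose a maximal subset of $T$ in which all distinct $u,u'$ satisfy $\abs{\Delta(u,u')}>\sqrt n$. It has at most $q\sqrt n$ elements by Lemma~\ref{lem:packing}. Assign to each $a\in T$ an element $a'$ of this subset with $\abs{\Delta(a,a')}\le\sqrt n$, and let $X$ be the union of these sets $\Delta(a,a')$. Define $X'$ from $T'$ in the same way.

If the conclusion fails, then $X\cap T'=\emptyset$ and $X\cap X'\cap R=\emptyset$. Let $P=R\cap X$ and $Q=R\setminus X$. Then $A_G[T,T'\cup Q]$ has at most $q\sqrt n$ distinct rows, $A_G[P,T']$ has at most $q\sqrt n$ distinct columns, and $A_G[P,Q]=0$. This contradicts the hypothesis.
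\end{proof}

The configuration that we will build is a version of the transformers in~\cite{DMT}. An \emph{array of order $m$} is a map $x\colon[m]^2\to V(G)$. It is a \emph{row array} if $x(i,j)$ depends only on $i$, and a \emph{column array} if it depends only on $j$. Arrays $x,y$ are \emph{linked} if $A_G(x(i,j),y(i',j'))$ depends only on the signs of $i-i'$ and $j-j'$ in $\{-,0,+\}$, and is not constant.

\begin{lemma}\label{lem:arrays}
Let $\cC$ be monadically dependent. For sufficiently large $m$, no graph in $\cC$ has arrays $x_0,\ldots,x_\ell$ of order $m$, with $1\le\ell\le6$, such that $x_0$ is a row array, $x_\ell$ is a column array, and consecutive arrays are linked.
\end{lemma}
\begin{proof}
The adjacency between $x_0$ and $x_1$ is a nonconstant function of the sign of $i-i'$ alone. So the $m$ vertices of $x_0$ are distinct. By Theorem~\ref{thm:break}, there are large sets $I_1,I_2$ of rows whose vertices in $x_0$ are at distance greater than $12$ in a $k$-flip, with $k$ independent of $m$.

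Color $(i,j)$ by the parts of the flip containing $x_0(i,j),\ldots,x_\ell(i,j)$. By two applications of the bipartite Ramsey theorem, we may shrink $I_1,I_2$ and choose a set $J$ of columns, all of size $13$, so that $I_1\times J$ and $I_2\times J$ are each monochromatic.

Fix one of these rectangles. For each $p<\ell$, there is a pair of signs for which $x_p(i,j)$ and $x_{p+1}(i',j')$ are always equal or adjacent in the flip. We can realize these signs by moving at most one position in each coordinate. Choose the rows forwards from the middle row and the columns backwards from the middle column. This gives a walk of length at most $6$ from a vertex of $x_0$ to the vertex of $x_\ell$ in the middle column. The two rectangles give the same last vertex, a contradiction.
\end{proof}

\begin{proposition}\label{prop:main}
For every monadically dependent pivot-minor ideal $\cC$, there is $K$ with the following property. If $G\in\cC$ has $n$ vertices and every graph pivot-equivalent to $G$ has complexity at most an integer $c$, then $G$ has rank-width at most $Kc^K\sqrt n$.
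\end{proposition}
\begin{proof}
Let $t$ be sufficiently large in terms of $\cC$, and take $g$ from Proposition~\ref{prop:bundle} with $s=2t$. Define
\[
q=34c^2,\qquad \gamma=gc^9,\qquad \kappa=\lceil3(2t^2+2q+2)\sqrt n\rceil,\qquad \kappa_i=(3\gamma)^{2t-i}\kappa\quad(0\le i\le2t),
\]
and let $\theta=9(t+1)\kappa_0$. Then
\begin{equation}\label{eq:sum}
\sum_{l>i}(\gamma\kappa_l+1)\le\tfrac23\kappa_i.
\end{equation}
As $\theta\le Kc^K\sqrt n$ for a suitable $K$, it suffices to show that $G$ has no tangle of order $\theta$. Suppose that $\cT$ is one, with rank function $r$. We will pivot repeatedly and keep the name $G$.

\step{Choosing bundles.}
Let $F_0=\emptyset$. For $i=1,\ldots,2t$, let $\cT_i=\cT_{F_{i-1}}$ be the tangle of order $\kappa_0$ in $G-F_{i-1}$ given by Lemma~\ref{lem:tangle}(3). Apply Proposition~\ref{prop:bundle} to $\cT_i$, with $\kappa_i$ and $U=\{u_1,\ldots,u_{i-1}\}$, to obtain $C_i$. Choose $u_i\in C_i$ and put
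\[
T_i=\Delta(C_i)\setminus F_{i-1},\qquad F_i=F_{i-1}\cup C_i\cup T_i.
\]
By Lemma~\ref{lem:tangle}(1), some $X_i\in\cT_i$ contains $C_i\cup T_i$ and has $\rho_{G-F_{i-1}}(X_i)\le\gamma\kappa_i+1$. Lemma~\ref{lem:tangle}(3) and~\eqref{eq:sum} give inductively $r(F_i)\le r(F_{i-1}\cup X_i)\le\frac23\kappa_0$. So the next tangle is defined.

All subsequent pivots will be outside $F_i$. By Lemma~\ref{lem:freeze}, they leave $\Delta(C_i)$ unchanged. If $\abs{C_i}\ne2$, then they also preserve the property that
\begin{equation}\label{eq:marker}
\Delta(u_l,u_i)\not\subseteq F_i\quad\text{for all }l<i.
\end{equation}

\step{Joining bundles.}
We treat the pairs $(i,j)\in[t]^2$ one at a time, maintaining a set $W$ with $\abs W\le2t^2\sqrt n$. Initially $W$ is empty. Let
\[
F=F_{2t}\cup W,\qquad T=T_i\setminus W,\qquad T'=T_{t+j}\setminus W,\qquad R=V(G)\setminus F.
\]
We claim that Lemma~\ref{lem:link} applies. Suppose that $\rank A_G[T\cup P,T'\cup Q]\le2q\sqrt n$ for a partition $(P,Q)$ of $R$. Since $r(F)\le\kappa_0$, Lemma~\ref{lem:tangle}(2) shows that $F\cup P$ or $F\cup Q$ has rank at most $2\kappa_0$. Assume the former; the other case is the same with $t+j$ in place of $i$. Let
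\[
P'=\Bigl(F\cup P\cup\bigcup_{l>i}X_l\Bigr)\setminus F_{i-1}.
\]
Then $r(F_{i-1}\cup P')\le(2t+2)\kappa_0<\theta/3$. The set $P'$ is covered by $T\cup P$, $W$, $C_i$, and the $X_l$ with $l>i$. Its complement in $G-F_{i-1}$ lies in $Q$ and avoids these $X_l$. The rows of $C_i$ agree on $Q$. Therefore
\[
\rho_{G-F_{i-1}}(P')\le2q\sqrt n+\abs W+1+\sum_{l>i}(\gamma\kappa_l+1)<\tfrac13\kappa+\tfrac23\kappa_i\le\kappa_i.
\]
So $T_i\subseteq P'\in\cT_i$, although $T_i$ has rank at least $\kappa_i$ in $\cT_i$. This proves the claim.

Apply Lemma~\ref{lem:link}, and denote its vertices by $a(i,j)$, $a'(i,j)$, $v(i,j)$, and, in case (ii), $b(i,j)$, $b'(i,j)$. Add $\Delta(a,a')$ to $W$, and in case (ii) also add $\Delta(b,b')$. By Lemma~\ref{lem:freeze}, these sets never change afterwards. Moreover, no vertex $v$ chosen later lies in them.

\step{Extracting arrays.}
Consider the final graph. For each $x\in T_l$, choose $e(x)\in C_l$ with $x\in\Delta(e(x),u_l)$. For $l<l'$ with $\abs{C_{l'}}\ne2$, use~\eqref{eq:marker} to choose $w(l,l')\notin F_{l'}$ distinguishing $u_l$ and $u_{l'}$. It distinguishes every vertex of $C_l$ from every vertex of $C_{l'}$.

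By the product Ramsey theorem, we may pass to large sets of rows and columns on which the following hold. The same case of Lemma~\ref{lem:link} always occurs. On each side, either all or none of the bundles have size two. The adjacency between any two of the named vertices depends only on their names, the relative order of their row indices, and the relative order of their column indices. The number of colors needed is an absolute constant, so the required $t$ depends only on $\cC$.

The vertex $v(i,j)$ distinguishes $a(i,j)$ and $a'(i,j)$, but a later vertex $v(i',j')$ does not. So $v$ is linked to $a$ or $a'$, say to $a$. Similarly, $a(i,j)$ distinguishes $e(a(i,j))$ and $u_i$, but $a(i',j)$ does not for $i'>i$, as it is outside $F_i$. So $a$ is linked to the row array $(u_i)$ or to $e(a)$. If the bundles on this side have size two, then $e(a)$ is itself a row array.

Otherwise, $A_G(w(i,i'),e(a(l,j)))$ takes different values for $l=i$ and $l=i'$. Its value for $i<l<i'$ thus differs from one of these two. Fix $i'$ as the last row in the first case, or $i$ as the first row in the second, and discard that row. We obtain a row array linked to $e(a)$.

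Hence at most three links lead from $v$ to a row array. The same argument leads from $v$ to a column array, omitting the first link in case (i) of Lemma~\ref{lem:link}. This contradicts Lemma~\ref{lem:arrays}.
\end{proof}

We will apply Proposition~\ref{prop:main} twice. The first application gives a weaker bound on rank-width, from which the following lemma will give a constant bound on the complexity.

\begin{lemma}\label{lem:division}
Let $0<\alpha<1$, and suppose that every $m$-vertex induced subgraph of an $n$-vertex graph $G$ has rank-width at most $am^\alpha$. Then $V(G)$ can be split recursively into singletons so that the following hold.
\begin{enumerate}[(1)]
\item Each set $P$ with $\abs P\ge2$ is split into sets $P_1,P_2$ of size at most $2\abs P/3$ such that $\rank A_G[P_1,P_2]\le2a\abs P^\alpha$.
\item For every real $k\ge1$, the partition $\cP_k$ into maximal sets of the recursion of size at most $k$ satisfies $\sum_{P\in\cP_k}\rho_G(P)=O(nk^{\alpha-1})$, where the constant depends only on $a$ and $\alpha$.
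\end{enumerate}
\end{lemma}
\begin{proof}
Given $P$, let $O\subseteq V(G)\setminus P$ index a column basis of $A_G[P,V(G)\setminus P]$. Then $\abs O=\rho_G(P)\le\abs P$. In a tree attaining the rank-width of $G[P\cup O]$, some edge has at least a third of $P$ on each side. It displays a partition $(P_1\cup O_1,P_2\cup O_2)$ of rank at most $2a\abs P^\alpha$. This gives (1), and
\[
\rho_G(P_i)=\rank A_G[P_i,P_{3-i}\cup O]\le2a\abs P^\alpha+\abs{O_i}.
\]
So the split increases the sum of cut-ranks by at most $4a\abs P^\alpha$. For each $i\ge0$, the sets with $(3/2)^ik<\abs P\le(3/2)^{i+1}k$ are disjoint. Their total contribution is at most $4an((3/2)^ik)^{\alpha-1}$, and summing over $i$ gives (2).
\end{proof}

\begin{proposition}\label{prop:linear}
Every monadically dependent pivot-minor ideal $\cC$ has linear neighborhood complexity.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:almost}, the $n$-vertex graphs in $\cC$ have complexity $n^{o(1)}$. So they have rank-width $O(n^{2/3})$ by Proposition~\ref{prop:main}.

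Let $G\in\cC$ and $\emptyset\ne W\subseteq V(G)$. Let $B\subseteq V(G)\setminus W$ consist of vertices with distinct nonempty neighborhoods in $W$. It suffices to show that $\abs B=O(\abs W)$, and we may assume that $V(G)=W\cup B$. Apply Lemma~\ref{lem:division} with $\alpha=2/3$. For $P\in\cP_k$, let $O$ index a column basis of $A_G[P,V(G)\setminus P]$. The vertices of $B\cap P$ have distinct nonzero rows on $(W\cap P)\cup O$, a set of size at most $2k$. Theorem~\ref{thm:almost} gives
\[
\abs{B\cap P}\le c_{1/6}(2k)^{1/6}\bigl(\abs{W\cap P}+\rho_G(P)\bigr).
\]
Summing over $P$, we get $\abs B\le O(k^{1/6})\abs W+O(k^{-1/6})(\abs W+\abs B)$. A sufficiently large constant $k$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
The graphs in question form a pivot-minor ideal. It is monadically dependent by Proposition~\ref{prop:dependent}, so its members have bounded complexity by Proposition~\ref{prop:linear}. By Proposition~\ref{prop:main}, they have rank-width $O(\sqrt n)$.

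Apply Lemma~\ref{lem:division} with $\alpha=1/2$, and order the vertices by always placing $P_1$ before $P_2$. The sets of the recursion that meet both an initial segment and its complement form a chain. The cut-rank of the segment is at most the sum of $\rank A_G[P_1,P_2]$ along this chain. This is $O(\sqrt n)$, since the sizes decrease geometrically.
\end{proof}

\section{Comparisons}\label{sec:comp}

\subsection{Brittleness and enumeration}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
If (1) fails, then Lemma~\ref{lem:lower} shows that (2)--(7) fail and gives the last assertion. Assume (1). Then (2), (3), (5), and (7) follow from Theorem~\ref{thm:main1} and Propositions~\ref{prop:dependent} and~\ref{prop:linear}. For an $n$-vertex graph $G\in\cC$, apply Lemma~\ref{lem:division} with $\alpha=1/2$. By submodularity, every union of parts of $\cP_k$ has cut-rank at most $\sum_{P\in\cP_k}\rho_G(P)=O(n/\sqrt k)$. This proves (4).

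It remains to prove (6). Let $c$ bound the complexity on $\cC$. By Lemma~\ref{lem:packing}, each member with at least two vertices has distinct $u,v$ with $\abs{\Delta(u,v)}\le34c^2$. It is determined by $u$, $v$, $\Delta(u,v)$, and the graph obtained by deleting $v$. By induction, $\cC$ has $2^{O(m\log m)}$ graphs on $[m]$.

For a set $P$ of the recursion, call its classes of vertices with equal neighborhoods outside $P$ its \emph{types}. There are at most $c\rho_G(P)+1$ types, and we number them arbitrarily. Suppose that $P$ is split into $P_1,P_2$, which have $m_P$ types in total. Record which type of $P$ contains each of these types, and the graph induced on one representative of each. This takes $O(m_P\log\abs P)$ bits and determines all adjacencies between the types of $P_1$ and those of $P_2$. These records and the shape of the recursion tree determine $G$ up to isomorphism.

If $k<\abs P\le3k/2$, then $P_1,P_2\in\cP_k$. So the sum of $m_P$ over these sets $P$ is $O(n/\sqrt k)$. Summing over $k=(3/2)^i$, we see that the whole description has $O(n)$ bits.
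\end{proof}

\subsection{Graph minors}

We explain how Theorem~\ref{thm:main1} contains the theorem of Alon, Seymour, and Thomas, apart from the dependence on the excluded minor. The \emph{fundamental graph} of a binary matroid represented by $(I\mid N)$ is the bipartite graph with biadjacency matrix $N$. Its pivot-minors are fundamental graphs of minors of the matroid, and its rank-width is one less than the branch-width of the matroid~\cite{Oum}. The connected graph $K_{t-1}^{(1)}$ is a fundamental graph of $M(K_t)$ and its dual, and of no other binary matroid.

Let $J$ have no $K_t$ minor, where $t\ge5$. A fundamental graph of $M(J)$ has no triangle as a pivot-minor, because it is bipartite. It has no $K_{t-1}^{(1)}$ pivot-minor, because $M(K_t)$ is not a minor of $M(J)$ and its dual is not graphic. So $M(J)$ has branch-width $O(\sqrt{\abs{E(J)}})$. If $J$ is not a forest, then $J$ and $M(J)$ have the same branch-width~\cite{HM,MT}. Since $\abs{E(J)}=O(\abs{V(J)})$ by Mader's theorem~\cite{Mader}, the graph $J$ has tree-width $O(\sqrt{\abs{V(J)}})$.

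Taking $J$ to be a square grid shows that the exponent in Theorem~\ref{thm:main1} cannot be improved, already for $H=K_3$ and $t=4$.

\section{An application}\label{sec:appl}

Mader's theorem says that large minimum degree forces a large complete minor. For pivot-minors, the role of the minimum degree is played by the smallest difference between two neighborhoods.

\begin{mainthree}
For every circle graph $H$ and positive integer $t$, there is an integer $q$ such that every graph on at least two vertices has a pivot-minor isomorphic to $H$ or $K_t^{(1)}$, or has two vertices whose neighborhoods differ in at most $q$ vertices.
\end{mainthree}
\begin{proof}
By Theorem~\ref{thm:main2}, there is an integer $c$ such that every graph $G$ with neither pivot-minor has complexity at most $c$. Lemma~\ref{lem:packing}, with $R=V(G)$ and all weights equal to $1$, gives distinct $u,v$ with $\abs{\Delta(u,v)}\le34c^2$.
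\end{proof}

\end{document}
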